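\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,d}
\newcommand{\kk}{\mathbf k}
\newcommand{\xx}{\mathbf x}
\newcommand{\uu}{\mathsf u}
\newcommand{\sX}{\mathsf X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sd}{\mathsf d}
\newcommand{\RR}{\mathrm R}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\by}{\langle y\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
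\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\title{Dynamics of a viscous helical vortex filament}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Navier--Stokes flow whose initial vorticity is a filament of circulation $\Gamma$ carried by a helix. For every $s<1/7$ and all large Reynolds numbers $\Gamma/\nu$, we prove that up to the time $T_{\rm adv}(\Gamma/\nu)^s$ the vorticity is a Gaussian tube around a rotating helix, with relative error $O(\sqrt{\nu t})$. The rate of rotation is given by the cut-off Biot--Savart law of Crow and Moore--Saffman. In particular, the viscous local induction conjecture of Gallay and \v{S}ver\'ak holds for helices. The proof adapts the Arnold energy for the relative vorticity that Zhang and Zhang \cite{ZZ} used for vortex rings. Unlike a ring, a viscous helix generates swirl, and the swirl acts on the vorticity with a strength that grows in time. We control this coupling through the differential rotation of the core.
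\end{abstract}
\maketitle

\section{Introduction}

Helical vortices are shed from the blade tips of propellers, rotors and wind turbines, and they are the simplest vortex filaments with both curvature and torsion. A thin helical vortex turns about its axis under its own induction while viscosity thickens its core. At high Reynolds number it should complete many turns before the core becomes comparable with the pitch. To confirm this, one has to show that the core survives and to compute the rate of turning. Helices are the natural case to treat after lines and circles, since these three are the only curves invariant under a one-parameter group of rigid motions. We work with the vorticity equation
\begin{equation}\label{NS}
\p_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=\nu\Delta\omega,
\qquad u=\curl(-\Delta)^{-1}\omega,
\end{equation}
in $\DD=\R^2\times(\R/2\pi\kappa\mathbb Z)$, where $u$ tends to zero at infinity. The initial vorticity is
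\begin{equation}\label{data}
\omega(0)=\Gamma\delta_{\cC_0},\qquad
\cC_\vt=\bigl\{(a\cos(\sigma+\vt),\,a\sin(\sigma+\vt),\,\kappa\sigma):\sigma\in\R\bigr\}.
\end{equation}
Here $a>0$ is the radius, $2\pi\kappa>0$ is the pitch, $\Gamma>0$ is the circulation, and $\delta_\cC$ is the unit tangent times arclength measure on $\cC$. The other signs of $\kappa$ and $\Gamma$ are obtained by isometries.

The advection time is $T_{\rm adv}=\kappa^2/\Gamma$ and the diffusion time is $T_{\rm dif}=\kappa^2/\nu$. We choose units in which $\Gamma=\kappa=1$, so that $\nu\ll1$ is the inverse Reynolds number, and we put $\beta=\sqrt{1+a^2}$. The Biot--Savart integral diverges on the filament. The cut-off law removes an arc of length $l$ on each side of the point of evaluation. For a Gaussian core it predicts that $\cC_\vt$ turns with the angular velocity
\begin{equation}\label{cutoff}
\varpi(t)=\frac1{2\pi}\int_{l(t)/\beta}^\infty
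\frac{(1-a^2)(1-\cos\sigma)-\sigma\sin\sigma}{\bigl(2a^2(1-\cos\sigma)+\sigma^2\bigr)^{3/2}}\dd\sigma,
\qquad l(t)=\sqrt{2e^{1-\gamma_E}\nu t},
\end{equation}
with $\gamma_E$ Euler's constant. The integrand equals $-(2\beta\sigma)^{-1}+O(\sigma)$ near zero, so that
\begin{equation}\label{cutoff2}
\varpi(t)=-\frac1{4\pi\beta}\log\frac1{\sqrt{\nu t}}+C(a)+O(\nu t).
\end{equation}
The logarithm is the binormal motion, and $C(a)$ contains the induction by the distant turns of the helix. The purpose of this paper is to derive this picture from \eqref{NS}--\eqref{data} for times up to a power of the Reynolds number.

\subsection{Helical vortices and the cut-off law}

Da Rios \cite{DR} found formally that a thin filament moves along its binormal with a speed proportional to its curvature. The cut-off law, which also gives the next term, was used by Crow \cite{Crow} and derived by formal asymptotics by Moore and Saffman \cite{MS}. For a circle, the length $l(t)$ above reproduces Saffman's speed of a viscous ring \cite{Saf}. The self-induction of a helix was analysed in \cite{Ricca,BW}, and for a Gaussian core in \cite{OF}. Sel\c{c}uk, Delbende and Rossi \cite{SDR} simulated viscous helical vortices. They observed a slowly evolving core in which viscosity creates a velocity along the helix, and they related this velocity to the vorticity.

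For the Euler equations, Jerrard and Seis \cite{JS} derived the binormal flow under the assumption that the vorticity stays concentrated. Rigidly rotating thin helices were constructed by D\'avila, del Pino, Musso and Wei \cite{DPMW}; see also \cite{CW,AMY}. Donati, Lacave and Miot \cite{DLM} and Guo and Zhao \cite{GZ} followed general concentrated helical vortices in time. These works on helices assume that the helical swirl, the component of the velocity along the symmetry lines, is zero. The Euler equations then reduce to the transport of one scalar. Viscosity destroys this reduction, because it does not preserve the absence of helical swirl \cite{JLNN}.

\subsection{Singular initial data and large Reynolds numbers}

Bedrossian, Germain and Harrop-Griffiths \cite{BGH} solved the Navier--Stokes equations for a short time starting from a smooth closed filament of any circulation. Helical flows of finite energy are globally regular \cite{MTL}, and Gancedo and Hidalgo-Torn\'e \cite{GHT} obtained a global smooth solution for the data \eqref{data}. In these results the viscosity is fixed, and the limit $\nu\to0$ is not described. Fontelos and Vega \cite{FV} and Fontelos, Ispizua and Vega \cite{FIV} identified the binormal motion of closed and open viscous filaments when $\Gamma/\nu$ is small.

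For large $\Gamma/\nu$, Gallay and \v{S}ver\'ak \cite{GS} justified the motion of a circular filament up to the time $T_{\rm adv}(\Gamma/\nu)^s$, for some small $s>0$. They combined an expansion of the core, as in Gallay's work on point vortices \cite{Ga}, with the viscous form of Arnold's method from \cite{GSA}. Expansions of arbitrary order were introduced for planar flows in \cite{DG}, and Zhang and Zhang \cite{ZZ} reached every $s<1$ for the ring. In \cite[Section 1.2]{GS} the circle is presented as a special case of a viscous local induction conjecture: a smooth closed filament should spread to the width $\sqrt{\nu t}$ and move by the binormal law as $\nu\to0$. A helix is a closed curve in $\DD$. To our knowledge, the literature contains no proof of this behaviour for a curve with torsion.

\subsection{Main result}

Write $\xx=(x,x_3)$ and $\kk=(-x_2,x_1,1)$. A function $f$ is \emph{helical} if $\kk\cdot\nabla f=0$, and a vector field $u$ is helical if $\kk\cdot\nabla u=e_3\times u$. A \emph{helical solution} is a smooth, helical, divergence-free solution of \eqref{NS} such that $\langle x\rangle^{12}\nabla^j\omega$ is bounded in $L^2(\DD)$ on compact time intervals, for every $j$. We measure errors in the norm
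\[
\|f\|_{t,\vt}=\sqrt{\nu t}\,\Bigl\|\Bigl\langle\frac{\dist(\cdot,\cC_\vt)}{\sqrt{\nu t}}\Bigr\rangle^{12}f\Bigr\|_{L^2(\DD)}.
\]
For $\nu t\le1$ it controls $\|f\|_{L^1(\DD)}$, and the Gaussian tube $e^{\nu t\Delta}\delta_{\cC_\vt}$ has norm of order one. We impose the initial condition in the form
\begin{equation}\label{trace}
\lim_{t\to0}\bigl\|\omega(t)-e^{\nu t\Delta}\delta_{\cC_0}\bigr\|_{t,0}=0.
\end{equation}

\begin{Theorem}\label{main}
Let $a>0$ and $s\in(0,1/7)$. There are $\nu_0,C,N>0$ with the following property. For $0<\nu\le\nu_0$, there is exactly one helical solution on $(0,\nu^{-s}]$ that satisfies \eqref{trace}. On this interval,
\begin{equation}\label{mainest}
\bigl\|\omega(t)-e^{\nu t\Delta}\delta_{\cC_{\bar\vt(t)}}\bigr\|_{t,\bar\vt(t)}\le C\sqrt{\nu t},
\end{equation}
where the phase satisfies $\bar\vt(0)=0$ and
\begin{equation}\label{mainspeed}
|\bar\vt'(t)-\varpi(t)|\le C\nu t\,|\log(\nu t)|^N.
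\end{equation}
The helical swirl $u\cdot\kk$ obeys
\begin{equation}\label{mainswirl}
\Bigl\|u\cdot\kk-\frac1{2\pi}+2\nu t\,\frac{\omega\cdot\kk}{|\kk|^2}\Bigr\|_{L^2(\DD)}\le C\nu t.
\end{equation}
\end{Theorem}

\begin{Remark}
The curves $\sigma\mapsto\cC_{-\sigma/\beta}$ move by the binormal flow. By \eqref{cutoff2}, the theorem gives, for every $\sigma>0$,
\[
\omega\Bigl(\frac{8\pi\sigma}{\log(1/\nu)}\Bigr)\rightharpoonup\delta_{\cC_{-\sigma/\beta}}\qquad\text{as }\nu\to0.
\]
This is the local induction conjecture for helices. The full interval is much longer, and contains a number of turns of order $\nu^{-s}\log(1/\nu)$. If $\bar\vt$ is replaced by the explicit phase $\int_0^t\varpi$, the error in \eqref{mainest} becomes $C\sqrt{\nu t}\,(1+t|\log(\nu t)|^N)$, which still tends to zero uniformly.
\end{Remark}

\begin{Remark}
The last term inside the norm in \eqref{mainswirl} has size $\sqrt{\nu t}$ in $L^2$. Thus the swirl varies across the core by an amount of order one, however small $\nu$ is.
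\end{Remark}

\begin{Remark}
The theorem concerns helical flows only; helices are expected to be unstable to other perturbations \cite{Wid}. The norm in \eqref{trace} is of the same kind as those in the fixed-point arguments of \cite{BGH,GHT}, but we prove existence and uniqueness directly. The exponent $1/7$ comes from Section~\ref{s5}. We do not know whether every $s<1$ is possible, as it is for rings.
\end{Remark}

\subsection{Proof strategy and new ingredients}

The first two of the following steps adapt the method of \cite{GS,ZZ}. The third has no counterpart for rings.

\smallskip
\noindent\textbf{Step 1. An approximate core with swirl.}
In rotating self-similar variables the flow is described by a relative vorticity $Z$ and a swirl $V$. In Section~\ref{s3} we expand both in $\sqrt{\nu t}$ and $\nu$, with coefficients that are polynomials in $\log(\nu t)$. A reversibility symmetry gives all the solvability conditions but one, and that one determines the angular velocity. To leading order $V=-2Z$.

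\smallskip
\noindent\textbf{Step 2. Arnold's energy for the relative vorticity.}
In Section~\ref{s4} we take from \cite{ZZ} the following scheme. The error is measured in the relative vorticity, with the exact Biot--Savart energy. The weight comes from a functional relation in the core and is nearly flat outside it. The impulse controls one first moment and the phase removes the other. Our outer weight depends only on time and on the distance to the axis, which neutralizes the unbounded coefficients of the helical Laplacian.

\smallskip
\noindent\textbf{Step 3. Mixing of the swirl.}
The swirl enters the equation for $Z$ with a coefficient $t$ relative to diffusion, so the dissipation cannot absorb it once $t$ is large. We take the error in $V+2Z$ as the second unknown. This removes the viscous source of swirl, and the remaining coupling involves only the non-radial part of that unknown. In Section~\ref{s5} we show that, after integration in time, the differential rotation makes this part smaller by a factor $\nu^{1/7}$. The argument is in the spirit of kinetic averaging \cite{Bou} and of resolvent proofs of enhanced dissipation \cite{LWZ,CZG}. Section~\ref{s6} combines the estimates.

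\subsection{Notation}

For $x\in\R^2$, $(r,\theta)$ are polar coordinates, $R_\sigma$ is the rotation by $\sigma$, and $b=|\kk|^2=1+r^2$. A prime, as in $b'$, indicates evaluation at a second point $x'$. We write $\{f,g\}=\p_1f\,\p_2g-\p_2f\,\p_1g$. For the self-similar variable $y\in\R^2$, $(\rho,\varphi)$ are polar coordinates, $\cP_0$ is the average over $\varphi$, and $m[f]=\int f\dd y$, $M[f]=\int yf\dd y$. We set
\begin{gather*}
G=\frac{e^{-\rho^2/4}}{4\pi},\qquad \Upsilon=\Delta^{-1}G,\qquad
\Omega=\frac{1-e^{-\rho^2/4}}{2\pi\rho^2},\qquad
\cA(\eta)=\frac{e^{\eta/4}-1}{\eta/4},\qquad \cA_0=\cA(\rho^2),\\
\cL=\Delta+\tfrac12y\cdot\nabla+1,\qquad
\Lambda f=\{\Upsilon,f\}+\{\Delta^{-1}f,G\},
\end{gather*}
where $\Delta^{-1}$ is convolution with $\frac1{2\pi}\log|y|$. Then $\{\Upsilon,f\}=\Omega\p_\varphi f$ and $\nabla\Upsilon=-\cA_0\nabla G$.

Let $\cS_\star$ be the space of smooth functions with finitely many angular Fourier modes whose derivatives of all orders have polynomial growth, and let $\cZ=G\cS_\star$. The relation $f=O_\cZ(\lambda)$ means that $|\p^\gamma f|\le C_\gamma\lambda\by^{N_\gamma}G$ for all $\gamma$. Constants depend only on $a$ and $s$, and the exponent $N$ may increase from line to line. Finally,
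\[
\ve=\sqrt{\nu t},\qquad \ell=\log(1/\ve),\qquad \tau=\log t,\qquad h=\nu^{1/7},\qquad \mu=\nu^{(1/7-s)/2}.
\]
We always assume $0<t\le\nu^{-s}$. Since $s<1/7$, for each fixed $N$ and all small $\nu$ we have
\begin{equation}\label{small}
\ve\ell^N\le h^3,\qquad (1+t\ell^N)h\le\mu,\qquad (\ve^3+\nu\ve)\ell^N\le\nu\mu.
\end{equation}

\section{Helical formulation and basic operators}\label{s2}

This section reduces \eqref{NS} to a planar system and describes the operators in it. The four lemmas are proved in Appendix~\ref{appA}.

\subsection{Relative vorticity, swirl and rotating coordinates}

We identify a helical function with its restriction to $x_3=0$. Then $\p_3=-\p_\theta$ and $\Delta_\xx=\Delta_x+\p_\theta^2$. Put $Lf=\dv_\xx(b^{-1}\nabla_\xx f)$, $\sd_\sigma=(|x-R_\sigma x'|^2+\sigma^2)^{1/2}$ and
\begin{equation}\label{green}
\cG(x,x')=\frac{|x|^2+|x'|^2}{4\pi}-\frac1{4\pi}\lim_{S\to\infty}
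\Bigl(\int_{-S}^S\frac{1+x\cdot R_\sigma x'}{\sd_\sigma}\dd\sigma-2\log S\Bigr).
\end{equation}
This kernel is symmetric and invariant under simultaneous rotations and reflections of $x$ and $x'$.

From now on we observe the flow from the Galilean frame that moves with velocity $e_3/2\pi$. In this frame $u\to-e_3/2\pi$ at infinity, and a fixed helix $\cC_\vt$ appears as $\cC_{\vt+t/2\pi}$. Reductions of the following type are classical; see \cite{JLNN,SDR}.

\begin{Lemma}\label{reduction}
The kernel $\cG$ is a fundamental solution of $L$. Let $\omega$ be a helical solution with $\int\omega_3\dd x=1$, and set
\[
v=u\cdot\kk,\qquad w=\frac{\omega\cdot\kk}{b},\qquad \zeta=w-\frac{2v}{b^2},\qquad \psi=\int\cG(\cdot,x')\zeta(x')\dd x'.
\]
Then $v\to0$ at infinity, $\int\zeta\dd x=1$,
\begin{equation}\label{uomega}
u=\frac{v\kk+\kk\times\nabla_\xx\psi}{b},\qquad \omega=w\kk-\frac{\kk\times\nabla_\xx v}{b},
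\end{equation}
and
\begin{equation}\label{system}
\p_t\zeta+\{\psi,w\}+\{v,v/b\}=\nu L(bw),\qquad
\p_tv+\{\psi,v\}=\nu(bLv-2w).
\end{equation}
Every pair of Schwartz functions $(\zeta,v)$ with $\int\zeta=1$ corresponds in this way to a helical, divergence-free vorticity.
\end{Lemma}

Without swirl, $\omega=\zeta\kk$. Thus $\zeta$ is the helical analogue of the relative vorticity $\omega_\theta/r$ of a ring.

Given a phase $\vt(t)$, let $\alpha=\vt'/2\beta$ and introduce $y$ and the profiles by
\begin{equation}\label{coords}
x=R_{\vt}(a+\ve y_1,\ \beta\ve y_2),\qquad
\zeta=\frac{Z}{\beta\ve^2},\quad w=\frac{W}{\beta\ve^2},\quad v=\frac V\beta,\quad \psi=\beta\Phi.
\end{equation}
Then $b=\beta^2+2a\ve y_1+\ve^2(y_1^2+\beta^2y_2^2)$ and
\[
W=Z+\frac{2\ve^2V}{b^2},\qquad \Phi=K_\ve Z=\int K_\ve(\cdot,y')Z(y')\dd y',\qquad K_\ve(y,y')=\beta^{-1}\cG(x,x').
\]
Derivatives, brackets and integrals now refer to $y$ unless stated otherwise. Define
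\[
\cT=\p_\tau-\tfrac12y\cdot\nabla-1,\qquad \Delta_0=\ve^2\Delta_\xx,\qquad \Delta_1f=\ve^2L(bf),\qquad \Delta_2f=\ve^2bLf.
\]
The operator $\cT+1$ is $t\p_t$ at a fixed point of the rotating frame. System \eqref{system} becomes $\RR_1=\RR_2=0$, where
\begin{equation}\label{scaled}
\begin{aligned}
\RR_1&=\cT Z-\Delta_1W+\nu^{-1}\{\Psi,Z\}+t\cB,&\qquad \Psi&=\Phi-\alpha b,\\
\RR_2&=\cT V-\Delta_2V+V+2W+\nu^{-1}\{\Psi,V\},& \cB&=\{\Phi,2V/b^2\}+\tfrac1{2\beta^2}\{V^2,1/b\}.
\end{aligned}
\end{equation}

We measure gradients and speeds by
\[
|\nabla f|_\ve=\ve|\nabla_\xx f|,\qquad \uu[F]=b^{-1/2}|\nabla F|_\ve.
\]
Then $|\nabla f|\lesssim|\nabla f|_\ve\lesssim b^{1/2}|\nabla f|$ and $-\int f\Delta_0f=\int|\nabla f|_\ve^2$. The operator $\Delta_2$ is the adjoint of $\Delta_1$, and $\Delta_2=\Delta_0-2\ve^2b^{-1}x\cdot\nabla_x$. Also $\nabla_\xx F\times\nabla_\xx f=\{F,f\}_x\,\kk$. Hence
\begin{equation}\label{elem}
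|\{F,f\}|\le\beta\,\uu[F]\,|\nabla f|_\ve,\qquad \uu[b]+\uu[1/b]\lesssim\ve,\qquad
|(\Delta_i-\Delta_0)f|\lesssim\ve(|\nabla f|_\ve+|f|).
\end{equation}

\subsection{Mass, impulse and phase}

\begin{Lemma}\label{identities}
Let $Z,V$ be Schwartz functions depending smoothly on $t$, and let $\alpha$ be arbitrary. Then
\begin{equation}\label{impulse}
\p_\tau m[Z]=m[\RR_1],\qquad \p_\tau\int bW=\int b\,\RR_1+2\ve^2\int\frac{\RR_2}{b}.
\end{equation}
If $M_2[Z]=0$ at all times, then
\begin{equation}\label{phase}
\alpha\int Z\p_1b=\int W\p_1\Phi-\nu\ve^2\int\Bigl(1+\frac2b\Bigr)y_2W-\frac{\ve^2}{2\beta^2}\int V^2\p_1\frac1b+\nu M_2[\RR_1].
\end{equation}
\end{Lemma}

\subsection{Expansion of the Green function}

Write $z=y-y'$.

\begin{Lemma}\label{kernel}
For small $\ve$,
\begin{equation}\label{K1}
\uu[K_\ve(\cdot,y')](y)\lesssim b'\,(\ve+|z|^{-1}).
\end{equation}
There are kernels $K_n(y,y')$, affine in $\ell$, such that for every $n\ge0$ the remainder $E_n=K_\ve-\sum_{j\le n}\ve^jK_j$ satisfies
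\begin{equation}\label{K2}
|E_n|+|\nabla_yE_n|\le C_n\ve^{n+1}\ell\,(\by\langle y'\rangle)^{n+5}(1+|z|^{-1}).
\end{equation}
Moreover,
\begin{equation}\label{K3}
|\nabla_yE_0|\lesssim\ve\ell\,\langle y'\rangle^3(1+|z|^{-1})\qquad\text{for }|y|\le2/h.
\end{equation}
We have $K_0=\frac1{2\pi}(\log|z|-\ell)+{\rm const}$, and the coefficient of $\ell$ in $K_1$ is linear in $(y,y')$. Each $K_n$ maps $\cZ$ into $\cS_\star$, is symmetric, is even in $(y_2,y_2')$, and has parity $(-1)^n$ in $(y,y')$.
\end{Lemma}

\begin{Lemma}\label{speed}
With $\varpi$ as in \eqref{cutoff},
\[
\frac\beta a\iint\p_{y_1}K_1(y,y')\,G(y)G(y')\dd y\dd y'=\frac1{2\pi}+\varpi(t)+O(\ve^2).
\]
\end{Lemma}

\subsection{Properties of the planar operators}

Let $\cZ'=\{f\in\cZ:\cP_0f=0,\ M[f]=0\}$, so that
\begin{equation}\label{split}
\cZ=\cP_0\cZ\oplus\R\,\p_1G\oplus\R\,\p_2G\oplus\cZ'.
\end{equation}
We use the following known facts. For (1) and (2) see \cite{Ga,GS,DG}; they are recalled in \cite[Section 2.4]{ZZ}. Part (3) goes back to \cite{GSA}; in this form it is \cite[Propositions 4.5 and 4.14]{GS}.

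\begin{Proposition}\label{planar}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\cL$ preserves each summand in \eqref{split}, and $\cL\p_jG=-\frac12\p_jG$. For $\lambda>0$, $\lambda-\cL$ is a bijection of $\cP_0\cZ$.
\item $\Lambda$ vanishes on the first three summands and is a bijection of $\cZ'$.
\item There are $c,C>0$ such that, for compactly supported $f$ in $L^2$ and in $H^1$ respectively,
\begin{equation}\label{P1}
\int\cA_0f^2+\int f\Delta^{-1}f\ge c\int\cA_0f^2-C\bigl(m[f]^2+|M[f]|^2\bigr),
\end{equation}
\begin{multline}\label{P2}
\int\cA_0|\nabla f|^2+f\,\nabla\cA_0\cdot\nabla f+\bigl(\tfrac14y\cdot\nabla\cA_0-\tfrac12\cA_0-1\bigr)f^2\\
\ge c\int\cA_0\bigl(|\nabla f|^2+\by^2f^2\bigr)-C\bigl(m[f]^2+|M[f]|^2\bigr).
\end{multline}
\end{enumerate}
\end{Proposition}

\section{Construction of approximate solutions}\label{s3}

We first solve \eqref{scaled} up to a small residual. We then extract from the approximate solution the weight for Arnold's energy.

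\subsection{The approximate core}

A subscript or superscript $a$ marks the quantities in \eqref{scaled} computed from $(Z_a,V_a,\alpha_a)$.

\begin{Proposition}\label{approx}
There are polynomials $Z_a,V_a,\alpha_a$ in $(\ve,\nu,\ell)$, with coefficients in $\cZ$, $\cZ$ and $\R$, such that:
\begin{enumerate}[label=(a\arabic*),leftmargin=*]
\item $|\RR_1^a|+|\RR_2^a|\lesssim\nu^5\ve\by^NG$.
\item $m[Z_a]=1$ and $M_2[Z_a]=0$.
\item $Z_a=G+O_\cZ(\ve)$ and $V_a=-2G+O_\cZ(\ve)$.
\item $\Sigma_a:=V_a+2Z_a=\ve^2\Sigma_*+O_\cZ(\nu\mu)$, where $\Sigma_*=O_\cZ(\ell^N)$ is radial.
\item $2\beta\alpha_a=\frac1{2\pi}+\varpi+O(\ve^2\ell^N)$.
\item $\uu[\Phi_a]+\uu[\Psi_a]\lesssim\by^{-1}+\ve\ell$ on $\R^2$, and $|\nabla\Psi_a-\nabla\Upsilon|\lesssim\ve\ell$ for $|y|\le2/h$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\textbf{Step 1. The formal solution.}
In $\nu\RR_1$ and $\nu\RR_2$ we write $\nu t=\ve^2$, replace $K_\ve$ by $\sum\ve^nK_n$, and expand the coefficients in powers of $\ve y$. We look for
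\[
Z=\sum_{n\ge0}\ve^nZ_n,\qquad V=\sum_{n\ge0}\ve^nV_n,\qquad \alpha=\sum_{n\ge0}\ve^n\alpha_n.
\]
Each $Z_n$, $V_n$, $\alpha_n$ is a formal power series in $\nu$ whose coefficients are polynomials in $\ell$, with values in $\cZ$ or $\R$. Note that $\p_\tau(\ve^nf)=\frac12\ve^n(n-\p_\ell)f$. We require the series to be invariant under the two substitutions
\[
\iota_1:(\nu,y_2)\mapsto(-\nu,-y_2),\qquad \iota_2:(\ve,y)\mapsto(-\ve,-y),
\]
in which $\ell$ is kept fixed. For such series, $\nu\RR_1$ and $\nu\RR_2$ are odd under $\iota_1$ and even under $\iota_2$, by Lemma~\ref{kernel}.

The equations of order $\ve^0$ hold with $Z_0=G$ and $V_0=-2G$. Put $\cM_n=\frac12(n-\p_\ell)-\cL$. At order $\ve^n$ with $n\ge1$ they read
\begin{align}
(\Lambda+\nu\cM_n)Z_n-2a\alpha_{n-1}\p_2G&=F_n,\label{Zn}\\
(\Omega\p_\varphi+\nu(\cM_n+1))V_n&=\widetilde F_n.\label{Vn}
\end{align}
Here $F_n$ is determined by $Z_j,V_j,\alpha_{j-1}$ with $j<n$, and $\widetilde F_n$ depends in addition on $Z_n$ and $\alpha_{n-1}$. Both have coefficients in $\cZ$ and are odd under $\iota_1$.

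We solve \eqref{Zn} along the decomposition \eqref{split}. On $\cZ'$, the operator $\Lambda+\nu\cM_n$ is inverted by a Neumann series in $\nu$. The $\p_2G$ component of $F_n$ defines $\alpha_{n-1}$, and we give $Z_n$ no such component. The radial and $\p_1G$ components of $F_n$ are even in $y_2$. They are therefore odd in $\nu$, hence divisible by $\nu$. On these two summands $\Lambda=0$, and $\cM_n$ is invertible by Proposition~\ref{planar}(1), since $\p_\ell$ is nilpotent on each polynomial.

Equation \eqref{Vn} is solved in the same way. Since $1/\Omega\in\cS_\star$, the operator $\Omega\p_\varphi$ is a bijection of $(1-\cP_0)\cZ$, and $\cP_0\widetilde F_n$ is divisible by $\nu$. The solutions have the required symmetries, so the induction continues. In particular $Z_n$ and $V_n$ have parity $(-1)^n$ in $y$, and $\alpha_1=0$. Finally, $F_n$ is a divergence. Thus $(n-\p_\ell)m[Z_n]=0$, which gives $m[Z_n]=0$.

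\smallskip
\noindent\textbf{Step 2. The first two orders.}
Take the coefficient of $\ve$ in \eqref{phase}. The terms containing $K_0$ cancel by antisymmetry, and we obtain
\begin{equation}\label{alpha0}
2a\alpha_0=\iint\p_{y_1}K_1(y,y')\,G(y)G(y')\dd y\dd y'.
\end{equation}
The coefficient of $\ell$ in $K_1G$ is a multiple of $y_1$. It contributes a multiple of $\p_2G$ to $F_1$, which is cancelled by $\alpha_0$. Hence $Z_1$, $V_1$ and the gradient of the $\ve$-coefficient of $\Psi$ do not depend on $\ell$.

Since $\{\Upsilon,G\}=0$, the series $\cB$ has no term of order $\ve^0$. At $\nu=0$ we therefore have
\begin{equation}\label{euler}
\{\Psi,Z\}=O(\ve^3),\qquad \{\Psi,V+2Z\}=O(\ve^3)
\end{equation}
as formal series. The series $V+2Z$ starts at order $\ve$. By \eqref{euler}, its $\ve$-coefficient at $\nu=0$ is radial. This coefficient is also odd, so it vanishes. Then the $\ve^2$-coefficient $\Sigma_*$ at $\nu=0$ is radial.

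\smallskip
\noindent\textbf{Step 3. Truncation.}
Keep the terms $\ve^n\nu^j$ with $n,j\le14$. Properties (a2)--(a4) follow from Steps 1 and 2 and \eqref{small}, and (a5) follows from \eqref{alpha0} and Lemma~\ref{speed}. In $\nu\RR_i^a$, the terms $\ve^n\nu^j$ with $n,j\le14$ vanish, as do all terms with $n=0$. The terms with $n=1$ do not contain $\ell$. Taylor's formula and \eqref{K2} give
\[
\nu|\RR_i^a|\lesssim(\ve\nu^{15}+\ve^{15}\ell^N)\by^NG.
\]
Since $\ve^{14}\ell^N\le h^{42}=\nu^6$, this is (a1). The first part of (a6) follows from \eqref{K1}, \eqref{elem} and $|\alpha_a|\lesssim\ell$. For the second part, write $\Phi_a-K_0G=E_0G+K_\ve(Z_a-G)$ and use \eqref{K3} and \eqref{K1}.
\end{proof}

\subsection{Functional relationship}

By \eqref{euler}, $\Psi_a$ is approximately a function of $Z_a$. We need only the derivative of this relation, to second order in $\ve$.

\begin{Proposition}\label{relation}
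There is a smooth function $\cA_\ve(t,y)$ such that, for $|y|\le\ell$,
\begin{gather}
|\cA_\ve-\cA_0|+|\nabla(\cA_\ve-\cA_0)|+|\p_\tau\cA_\ve|\lesssim\ve\ell^N\cA_0,\label{A1}\\
|\nabla\Psi_a+\cA_\ve\nabla Z_a|+|\{\Psi_a,\log\cA_\ve\}|\lesssim\nu\mu.\label{A2}
\end{gather}
\end{Proposition}

\begin{proof}
Let $Z^E$ and $\Psi^E$ be the formal series $Z$ and $\Psi$ at $\nu=0$, truncated after $\ve^2$. Let $\eta=\rho^2+\ve\eta_1+\ve^2\eta_2$ be the Taylor polynomial in $\ve$ of $-4\log(4\pi Z^E)$. Write $\Upsilon=f_0(\rho^2)$, so that $f_0'(\eta)=(1-e^{-\eta/4})/(4\pi\eta)$. Then
\[
\Psi^E-f_0(\eta)={\rm const}+\ve g_1+\ve^2g_2+O(\ve^3),
\]
where $\eta_j$ and $g_j$ are polynomials in $\ell$ with values in $\cS_\star$. By \eqref{euler}, the bracket of this expression with $\eta$ is $O(\ve^3)$. Hence $g_1$ is radial and odd, so $g_1=0$, and then $g_2$ is radial. Set
\[
\cA_\ve=\cA(\eta)+\ve^2\,\frac{2\p_\rho g_2}{\rho\,G}.
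\]
Here $\rho^{-1}\p_\rho g_2=\int_0^1(\Delta g_2)(\sigma y)\sigma\dd\sigma$ lies in $\cS_\star$. On $|y|\le\ell$, polynomial factors are powers of $\ell$, and $\cA_0\approx\by^{-2}G^{-1}$. This gives \eqref{A1}.

We have $\cA(\eta)\nabla(e^{-\eta/4}/4\pi)=-\nabla f_0(\eta)$ and $(2\p_\rho g_2/\rho G)\nabla G=-\nabla g_2$. Therefore $\nabla\Psi^E+\cA_\ve\nabla Z^E=O(\ve^3\ell^N)$. Since $\{\Psi^E,\eta\}=O(\ve^3\ell^N)$ and the last term of $\cA_\ve$ is radial, also $\{\Psi^E,\log\cA_\ve\}=O(\ve^3\ell^N)$. By \eqref{K2}, replacing $(\Psi^E,Z^E)$ by $(\Psi_a,Z_a)$ changes both expressions by $O((\ve^3+\nu\ve)\ell^N)$. Now use \eqref{small}.
\end{proof}

\section{Estimation of the error}\label{s4}

In this section we prove an energy inequality in which every term is controlled except the non-radial part of the swirl.

\subsection{Weight function and norms}

Set
\[
H_\infty=(\ve^{-6}+\ve^{-2}b)^{15},\qquad \I=\{|y|<\ell,\ \cA_\ve<H_\infty\},\qquad \II=\R^2\setminus\I,
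\]
and define
\[
(H,\varrho)=(\cA_\ve,\by)\ \text{ on }\I,\qquad (H,\varrho)=(H_\infty,1)\ \text{ on }\II.
\]
For small $\ve$ we have $\cA_\ve>H_\infty$ on $|y|=\ell$, so $H$ is locally Lipschitz in $(t,y)$. Let
\[
\dot H=(\cT+1)H,\qquad \cU=-\frac{\dot H}{2H}-\frac14|\nabla\log H|_\ve^2.
\]

\begin{Lemma}\label{weight}
The disc $|y|\le\sqrt\ell$ lies in $\I$, and
\begin{gather}
\by^{30}\lesssim H\lesssim G^{-1},\qquad |\nabla\log H|_\ve\lesssim\varrho,\qquad H\ge\ve^{-90}\ \text{ on }\II,\label{W1}\\
\cU\ge\tfrac3{64}|y|^2-C\ve\ell^N\ \text{ on }\I,\qquad \cU\ge7\ \text{ on }\II,\label{W2}\\
\|\{\Psi_a,\log H\}\|_{L^\infty}+\bigl\|H^{-1/2}|\nabla\Psi_a+H\nabla Z_a|_\ve\bigr\|_{L^2}\lesssim\nu\mu.\label{W3}
\end{gather}
\end{Lemma}

\begin{proof}
We have $H_\infty\approx(\ve^{-6}+|y|^2)^{15}$. Since $(\cT+1)b=0$, also $\dot H_\infty\le-15H_\infty$, and
\[
|\nabla\log H_\infty|_\ve=\frac{30\,\ve r}{\ve^{-4}+b}\le15\ve^3.
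\]
The formula $\cA(\eta)=\int_0^1e^{\sigma\eta/4}\dd\sigma$ shows that $\nabla\log\cA_0=\varkappa y/2$ with $\frac12\le\varkappa\le1$. By \eqref{A1}, $\cU=(2\varkappa-\varkappa^2)|y|^2/16+O(\ve\ell^N)$ on $\I$. These facts give the first assertion, \eqref{W1} and \eqref{W2}.

On $\I$, \eqref{W3} follows from \eqref{A2}. On $\II$, the bracket is $O(\ve^3)$ by (a6). There we also have $H^{-1/4}\le\ve^{22}$, and hence
\[
H^{-1/2}|\nabla\Psi_a|_\ve+H^{1/2}|\nabla Z_a|_\ve\lesssim\ve^{22}\bigl(\by^{-6}+\by^NG^{1/4}\bigr).\qedhere
\]
\end{proof}

We use the norms
\[
\|f\|_X^2=\int Hf^2,\qquad \|f\|_D^2=\int H(|\nabla f|_\ve^2+\varrho^2f^2),\qquad
\|f\|_{D'}=\sup_{\|g\|_D\le1}\int Hfg.
\]
With $\tilde f=H^{1/2}f$, \eqref{W1} and Ladyzhenskaya's inequality give
\begin{equation}\label{tilde}
\|f\|_D^2\approx\int|\nabla\tilde f|_\ve^2+\varrho^2\tilde f^2,\qquad \|\tilde f\|_{L^4}^2\lesssim\|f\|_X\|f\|_D.
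\end{equation}

\begin{Lemma}\label{basic}
We have
\begin{gather}
\|\uu[K_\ve f]\|_{L^\infty}\lesssim\|f\|_D,\qquad \|\{F,f\}\|_{D'}\lesssim\|\uu[F]f\|_X,\qquad \|\Delta_0f\|_{D'}\lesssim\|f\|_D,\label{B1}\\
\Bigl|\int g\,\p_1K_\ve f\Bigr|+\frac1{\ve\ell}\Bigl|\int g\,\p_1K_\ve f+f\,\p_1K_\ve g\Bigr|\lesssim\|f\|_X\|g\|_X.\label{B2}
\end{gather}
If $m[f]=0$, then $\|H^{-1}K_\ve f\|_D\lesssim\|f\|_D$.
\end{Lemma}

\begin{proof}
By \eqref{K1}, $\uu[K_\ve f]\lesssim\|bf\|_{L^1}+\|bf\|_{L^4}$, and \eqref{tilde} applies. The other two bounds in \eqref{B1} follow from an integration by parts, \eqref{elem} and $|\nabla(Hg)|_\ve\lesssim H(|\nabla g|_\ve+\varrho|g|)$. For \eqref{B2}, write $K_\ve=K_0+E_0$ and use \eqref{K2} and the antisymmetry of $\nabla_yK_0$. If $m[f]=0$, then $K_0f=\Delta^{-1}f$, and \eqref{K2} gives $|K_\ve f|\lesssim\by^5\|f\|_D$. Also $|\nabla K_\ve f|_\ve\lesssim\by\|f\|_D$. The last assertion now follows from \eqref{W1}.
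\end{proof}

\subsection{Coercivity of the energy and the dissipation}

Define
\begin{equation}\label{Q}
\cQ[f]=-\int Hf\Delta_0f-\frac12\int(\dot H+H)f^2=\int|\nabla\tilde f|_\ve^2+\bigl(\cU-\tfrac12\bigr)\tilde f^2.
\end{equation}
The second form is obtained by integrating by parts.

\begin{Proposition}\label{coercive}
There are $c,C>0$ such that $\cQ[f]+\|f\|_X^2\ge c\|f\|_D^2$ for all $f$. If $m[q]=0$ and $\phi=K_\ve q$, then
\begin{equation}\label{coer}
\|q\|_X^2+\int\phi q\ge c\|q\|_X^2-C|M[q]|^2,\qquad
\cQ[q]-\int\phi\,\Delta_0q\ge c\|q\|_D^2-C|M[q]|^2.
\end{equation}
\end{Proposition}

\begin{proof}
The first claim follows from \eqref{Q}, \eqref{W2} and \eqref{tilde}. For \eqref{coer} we separate the core from the tail, as in \cite{GS,ZZ}. By \eqref{W1}, the part of $q$ in $|y|\ge\sqrt\ell/2$ contributes $O(\ell^{-1})\|q\|_X$ to $m[q]$ and $M[q]$, and $O(\ell^{-1})\|q\|_X^2$ to $\int q\Delta^{-1}q$. By \eqref{K2}, $\int\phi q=\int q\Delta^{-1}q+O(\ve\ell)\|q\|_X^2$. We apply \eqref{P1} to the restriction of $q$ to $|y|\le\sqrt\ell$ and use \eqref{A1}. This proves the first inequality.

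Since $L\cG=\delta$, we have $\Delta_2\phi=\beta^{-2}bq$. Together with \eqref{elem} and Lemma~\ref{basic}, this gives
\[
\int\phi\,\Delta_0q=\int q^2+O(\ve)\|q\|_D^2.
\]
Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ on $|y|\le\sqrt\ell/2$, $\chi_1=0$ on $|y|\ge\sqrt\ell$, and $|\nabla\chi_i|\lesssim\ell^{-1/2}$. By \eqref{Q},
\[
\cQ[q]-\int q^2=\sum_{i=1,2}\Bigl(\cQ[\chi_iq]-\int(\chi_iq)^2\Bigr)+O(\ell^{-1})\|q\|_X^2.
\]
On the support of $\chi_2$ we have $\cU-\frac12-H^{-1}\gtrsim\varrho^2$, so the term $i=2$ is at least $c\|\chi_2q\|_D^2$. By \eqref{A1}, the term $i=1$ differs from the left side of \eqref{P2} for $f=\chi_1q$ by $O(\ve\ell^N)\|q\|_D^2$. The second inequality follows for small $\ve$.
\end{proof}

\subsection{The error and its moments}\label{setup}

We use the standard local theory for \eqref{NS} in $L^1\cap L^2(\DD)$, which is subcritical because the Biot--Savart operator maps this space into $L^6$. Solutions are unique, they become smooth at once, they propagate polynomial weights and helical symmetry, and they can be continued while their norm is bounded.

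Let $\vt_a(t)=2\beta\int_0^t\alpha_a$, and fix $t_0\in(0,\nu^{-s})$. Consider the helical solution whose profiles at time $t_0$, for the phase $\vt_a(t_0)$, are $(Z_a,V_a)(t_0)$. Its vorticity is a Schwartz function of $x$. All the estimates below are uniform in $t_0$. For $t\ge t_0$, let $\vt(t)$ be the polar angle of $\int x\zeta\dd x$, continued from $\vt(t_0)=\vt_a(t_0)$. This choice means that $M_2[Z]=0$. Define
\begin{gather*}
q=Z-Z_a,\qquad V_*=V-V_a,\qquad p=V_*+2q,\qquad \phi=K_\ve q,\qquad \alpha_*=\alpha-\alpha_a,\\
\sX=\|q\|_X+\|p\|_X,\qquad \sD=\|q\|_D+\|p\|_D.
\end{gather*}
Until the end of Section~\ref{s5}, we work on an interval $[t_0,t_1]\subset(0,\nu^{-s}]$ on which the solution exists, $\int x\zeta\dd x\ne0$, and
\begin{equation}\label{boot}
\sX\le\nu^2.
\end{equation}

\begin{Lemma}\label{moments}
We have $m[q]=M_2[q]=0$ and
\[
|M_1[q]|\lesssim\ve\sX+\nu^5\ve,\qquad |\alpha_*|\lesssim\ell\sX+\nu^6.
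\]
\end{Lemma}

\begin{proof}
The two equalities follow from (a2). By \eqref{impulse} and (a2), $m[\RR_1^a]=0$. We may thus replace $b$ by $b-\beta^2$ in $\int b\RR_1^a$, and (a1) gives $|\p_\tau\int bW_a|\lesssim\nu^5\ve^2$. The exact impulse $\int bW$ is constant. Integration from $t_0$ yields
\[
\Bigl|\int bq+2\ve^2\int V_*/b\Bigr|\lesssim\nu^5\ve^2.
\]
The left side is $|2a\ve M_1[q]+O(\ve^2\sX)|$, which proves the first bound.

Next subtract the identities \eqref{phase} for the exact and approximate solutions. The coefficient of $\alpha_*$ is $\int Z\p_1b=2a\ve+O(\ve^2)$. By \eqref{B2}, $\int Z\p_1\Phi-\int Z_a\p_1\Phi_a=O(\ve\ell\sX)$. The residual contributes $O(\nu^6\ve)$. All other terms, including $\alpha_a\int q\p_1b=2\ve^2\alpha_aM_1[q]$, are $O(\ve^2\ell\sX)$.
\end{proof}

\subsection{Equations for the error}

Let $c_0=2\beta^{-4}$ and $\Lambda_aq=\{\Psi_a,q\}+\{\phi,Z_a\}$. Let $\Xi=4c_0G-\Sigma_*$, which is radial and $O_\cZ(\ell^N)$.

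\begin{Lemma}\label{equations}
The errors satisfy
\begin{align}
\cT q-\Delta_0q+(\nu^{-1}-2c_0t)\Lambda_aq&=-c_0t\{\Psi_a,p\}+\nu^{-1}\alpha_*\{b,Z_a\}+f_1,\label{qeq}\\
\cT p-\Delta_0p+p+(\nu^{-1}+2c_0t)\{\Psi_a,p\}&=4c_0t\{\Psi_a,q\}+t\{\phi,\Xi\}+f_2,\label{peq}
\end{align}
where $\|f_1\|_{D'}+\|f_2\|_{D'}\lesssim\mu\sD+\nu^5\ve$.
\end{Lemma}

\begin{proof}
All remainders in this proof are measured in $D'$ by means of \eqref{B1}. We have
\begin{align*}
\cB-\cB_a={}&c_0\bigl(\{\Phi_a,V_*\}+\{\phi,V_a\}\bigr)+\{\Phi_a,(2b^{-2}-c_0)V_*\}+\{\phi,(2b^{-2}-c_0)V_a\}\\
&+\{\phi,2V_*/b^2\}+\tfrac1{2\beta^2}\{(2V_a+V_*)V_*,1/b\}.
\end{align*}
Since $|2b^{-2}-c_0|\lesssim\min(1,\ve|y|)$, (a6) shows that the two terms with this factor are $O(\ve\ell\sD)$. The next term is $O(\sX\sD)$. The last is $O(\ve\sX+\ve\sX\sD)$, by \eqref{elem} and \eqref{tilde}. In the first term we replace $\Phi_a$ by $\Psi_a$ and $V_a$ by $-2Z_a$, at a cost $O(\ve\ell\sD)$. As $V_*=p-2q$, we get
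\begin{equation}\label{Bdiff}
t(\cB-\cB_a)=c_0t\{\Psi_a,p\}-2c_0t\Lambda_aq+O(\mu\sD).
\end{equation}

Now subtract the approximate equations from $\RR_1=0$ and from $\RR_2+2\RR_1=0$. By \eqref{elem}, we may replace $\Delta_1$ and $\Delta_2$ by $\Delta_0$, and $W-W_a$ by $q$, at a cost $O(\ve\sD)$. The transport terms give
\begin{gather*}
\nu^{-1}\bigl(\Lambda_aq-\alpha_*\{b,Z_a\}+\{\phi-\alpha_*b,q\}\bigr),\\
\nu^{-1}\bigl(\{\Psi_a,p\}+\{\phi,\Sigma_a\}-\alpha_*\{b,\Sigma_a\}+\{\phi-\alpha_*b,p\}\bigr).
\end{gather*}
The last term in each line is $O(\nu^{-1}(\sD+\ve|\alpha_*|)\sX)=O(\nu\sD)$, by \eqref{boot} and Lemma~\ref{moments}. By (a4), $\nu^{-1}\{\phi,\Sigma_a\}=t\{\phi,\Sigma_*\}+O(\mu\sD)$ and
\[
\nu^{-1}\alpha_*\{b,\Sigma_a\}=O\bigl(\ve|\alpha_*|(1+t\ell^N)\bigr)=O(\mu\sD+\nu^5\ve).
\]
Finally $t\{\phi,Z_a-G\}=O(\mu\sD)$, and the residuals are $O(\nu^5\ve)$ by (a1). Adding \eqref{Bdiff} to the first equation, and twice \eqref{Bdiff} to the second, proves the lemma.
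\end{proof}

\subsection{The energy inequality}

The energy and the non-radial part of the swirl error are
\[
\cE=\frac12\Bigl(\|q\|_X^2+\int\phi q+\|p\|_X^2\Bigr),\qquad
[p]=\bigl\|\by^{-1}(1-\cP_0)\tilde p\bigr\|_{L^2(|y|\le1/h)}.
\]

\begin{Proposition}\label{energy}
For small $\nu$,
\begin{equation}\label{EI}
\p_\tau\cE+c\sD^2\lesssim\mu h^{-2}[p]^2+\nu^{10}\ve^2.
\end{equation}
\end{Proposition}

\begin{proof}
In the physical variables of the rotating frame, $\int\phi q$ is a quadratic form with the symmetric, time-independent kernel $\beta^{-1}\cG$. Hence $\p_\tau\int\phi q=2\int\phi\,\cT q$. This is the helical form of the cancellation, used in \cite{ZZ}, between the time derivative of the kernel and the drift in $\cL$. It follows that
\[
\p_\tau\cE=\int(Hq+\phi)\cT q+\int Hp\,\cT p+\frac12\int(\dot H+H)(q^2+p^2).
\]
Inserting \eqref{qeq} and \eqref{peq}, we find
\[
\p_\tau\cE+\Bigl(\cQ[q]-\int\phi\,\Delta_0q\Bigr)+\bigl(\cQ[p]+\|p\|_X^2\bigr)=\cJ_1+\cJ_2+\cJ_3+\cJ_4,
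\]
where
\begin{align*}
\cJ_1&=-(\nu^{-1}-2c_0t)\int(Hq+\phi)\Lambda_aq-(\nu^{-1}+2c_0t)\int Hp\{\Psi_a,p\},\\
\cJ_2&=\nu^{-1}\alpha_*\int(Hq+\phi)\{b,Z_a\},\qquad \cJ_3=\int(Hq+\phi)f_1+\int Hpf_2,\\
\cJ_4&=-c_0t\int(Hq+\phi)\{\Psi_a,p\}+4c_0t\int Hp\{\Psi_a,q\}+t\int Hp\{\phi,\Xi\}.
\end{align*}

\noindent\textbf{Step 1. Estimation of $\cJ_1$, $\cJ_2$ and $\cJ_3$.}
Integration by parts gives
\[
\int(Hq+\phi)\Lambda_aq=-\frac12\int\{\Psi_a,H\}q^2+\int q\bigl(\{\phi,\Psi_a\}+H\{\phi,Z_a\}\bigr)
\]
and $\int Hp\{\Psi_a,p\}=-\frac12\int\{\Psi_a,H\}p^2$. By \eqref{W3} and \eqref{B1}, $|\cJ_1|\lesssim\mu\sD^2$. The operator $\{b,\cdot\}$ is a multiple of $\p_\theta$, so it commutes with $K_\ve$. Thus
\[
\int(Hq+\phi)\{b,Z_a\}=\int q\bigl(\{b,\Psi_a\}+H\{b,Z_a\}\bigr),
\]
and \eqref{W3} gives $|\cJ_2|\lesssim\mu\ve|\alpha_*|\sX$. By Lemma~\ref{basic}, $\|q+\phi/H\|_D\lesssim\sD$. Lemmas~\ref{moments} and~\ref{equations} now yield
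\[
|\cJ_1|+|\cJ_2|+|\cJ_3|\lesssim\mu\sD^2+\nu^5\ve\sD.
\]

\noindent\textbf{Step 2. Estimation of $\cJ_4$.}
By \eqref{W3}, both $\int Hp\{\Psi_a,f\}$ and $-\int Hf\{\Psi_a,p\}$ equal $\int\tilde p\{\Psi_a,\tilde f\}$ up to $O(\nu\sX\|f\|_X)$. By (a6), $\uu[\Psi_a]\lesssim h$ for $|y|\ge1/h$, and
\begin{equation}\label{rotation}
\{\Psi_a,\tilde f\}=\Omega\p_\varphi\tilde f+O(h^3|\nabla\tilde f|)\qquad\text{for }|y|\le2/h.
\end{equation}
The function $\Omega\p_\varphi\tilde f$ has zero angular mean and is $O(\by^{-1}|\nabla\tilde f|)$. Therefore
\[
\Bigl|\int Hp\{\Psi_a,f\}\Bigr|+\Bigl|\int Hf\{\Psi_a,p\}\Bigr|\lesssim([p]+h\sD)\|f\|_D.
\]
We use this with $f=q$ and with $f=q+\phi/H$.

The last integral in $\cJ_4$ is $\int\tilde pH^{1/2}\{\phi,\Xi\}$. We replace $H^{1/2}$ by $\cA_0^{1/2}\mathbf 1_{|y|\le1/h}$, at a cost $O(h\ell^N\sD^2)$. Indeed, \eqref{A1} applies on $\I\cap\{|y|\le1/h\}$. Elsewhere $G^{1/4}\lesssim h$, and both weights are $O(G^{-1/2})$. Since $\cA_0^{1/2}\{\phi,\Xi\}$ has zero angular mean, what remains is $O(\ell^N[p]\sD)$. By \eqref{small},
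\[
|\cJ_4|\lesssim t\ell^N([p]+h\sD)\sD\lesssim\mu\sD^2+\mu h^{-2}[p]^2.
\]
Proposition~\ref{coercive}, Lemma~\ref{moments} and Young's inequality give \eqref{EI}.
\end{proof}

\section{Estimation of the non-radial swirl}\label{s5}

The trivial bound $[p]\le\sD$ is too weak for \eqref{EI}. We gain a factor $h$ from the rotation term in \eqref{peq}. The first step is a stationary estimate.

\begin{Lemma}\label{resolvent}
Let $\lambda\in\R$. Let $g\in H^1(\R^2;\mathbb C)$ be supported in $|y|\le2/h$, and suppose that $(\Omega-\lambda)g=F_1+F_2$. Then, uniformly in $\lambda$,
\[
\|\by^{-1}g\|_{L^2}\lesssim h\|g\|_{H^1}+h^{-2}\|F_1\|_{L^2}+h^{-5}\|F_2\|_{H^{-1}}.
\]
\end{Lemma}

\begin{proof}
Let $\rho_*$ minimize $|\Omega-\lambda|$ on $[0,2/h]$, and put $d=h\langle\rho_*\rangle$. The derivative of $\Omega$ with respect to $\rho^2$ is negative and of size $\langle\rho\rangle^{-4}$. Hence, for $\rho\le2/h$ and $|\rho-\rho_*|\ge d$,
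\[
\langle\rho\rangle|\Omega(\rho)-\lambda|\ge\langle\rho\rangle|\Omega(\rho)-\Omega(\rho_*)|
\approx\frac{|\rho^2-\rho_*^2|}{\langle\rho\rangle\langle\rho_*\rangle^2}
\ge h\,\frac{\rho+\rho_*}{\langle\rho\rangle\langle\rho_*\rangle}\gtrsim h^2.
\]
In the last step we used $\rho+\rho_*\ge h$ when both radii are at most $1$, and $\min(\rho,\rho_*)\le2/h$ otherwise.

Let $\chi(\rho)\in[0,1]$ vanish for $|\rho-\rho_*|\le d$ and equal $1$ for $|\rho-\rho_*|\ge2d$, with $|\chi'|\le1/h$. On $\rho\le2/h$, the multiplier $\mathfrak m=\chi\langle\rho\rangle^{-1}(\Omega-\lambda)^{-1}$ satisfies $|\mathfrak m|\lesssim h^{-2}$ and $|\mathfrak m'|\lesssim h^{-4}$. Testing the equation with $\mathfrak m\chi\by^{-1}\bar g$ gives
\[
\|\chi\by^{-1}g\|_{L^2}^2\lesssim h^{-2}\|F_1\|_{L^2}\|\chi\by^{-1}g\|_{L^2}+h^{-4}\|F_2\|_{H^{-1}}\|g\|_{H^1}.
\]
This bounds $\chi\by^{-1}g$ as required.

In the layer $|\rho-\rho_*|\le2d$, write
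\[
g(\rho,\varphi)=g(\rho+4d,\varphi)-\int_0^{4d}\p_\rho g(\rho+\sigma,\varphi)\dd\sigma.
\]
Here $\chi(\rho+4d)=1$, and $\langle\rho+\sigma\rangle\approx\langle\rho_*\rangle$. The density of the measure $\rho\dd\rho$ is increasing. Thus the norm of $\by^{-1}g$ on the layer is at most $C\|\chi\by^{-1}g\|_{L^2}+Ch\|\nabla g\|_{L^2}$.
\end{proof}

Write $\tau_i=\log t_i$ and $\ve_1=\sqrt{\nu t_1}$, and put
\[
\cN=\sup_{[t_0,t_1]}\sX^2+\int_{\tau_0}^{\tau_1}\sD^2\dd\tau.
\]

\begin{Proposition}\label{mixing}
We have $\displaystyle\int_{\tau_0}^{\tau_1}[p]^2\dd\tau\lesssim h^2(\cN+\nu^{10}\ve_1^2)$.
\end{Proposition}

\begin{proof}
Let $\chi$ be a smooth radial function equal to $1$ on $|y|\le1$ and supported in $|y|\le2$. Let $\varsigma(\tau)=\min(1,h^{-2}(\tau_1-\tau))$. Define $g=\varsigma(\tau)\chi(hy)\tilde p$ on $[\tau_0,\tau_1]$, and extend it by zero. Since $p(t_0)=0$, the extension has no jumps in time. By \eqref{tilde}, $\|g\|_{H^1}\lesssim\sD$.

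Multiply \eqref{peq} by $\nu\varsigma\chi(hy)H^{1/2}$. We claim that the result is
\begin{equation}\label{geq}
(\nu\p_\tau+\Omega\p_\varphi)g=F_1+F_2,\qquad
\|F_1\|_{L^2}\lesssim h^3\sD+\nu|\varsigma'|\sX,\qquad \|F_2\|_{H^{-1}}\lesssim h^6(\sD+\nu^5\ve).
\end{equation}
Take $F_2=\nu\varsigma\chi(hy)H^{1/2}(\Delta_0p+f_2)$. Since $\varrho\lesssim1/h$ on the support, $\|\chi(hy)H^{-1/2}f\|_D\lesssim h^{-1}\|f\|_{H^1}$ for every $f$. As $\nu=h^7$, the bound on $F_2$ follows from \eqref{B1} and Lemma~\ref{equations}. Apart from the term with $\varsigma'$, $F_1$ consists of:
\begin{itemize}[leftmargin=*]
\item the error in \eqref{rotation}, of size $h^3\sD$;
\item the drift $\frac\nu2y\cdot\nabla p$, of size $\nu h^{-1}\sD$;
\item the terms containing $\nu\p_\tau\log H$ and $\{\Psi_a,\log H\}$, of size $\nu\sD$;
\item the terms of \eqref{peq} with a factor $t$, of size $\ve^2\ell^N\sD$.
\end{itemize}
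This proves \eqref{geq}.

Take the Fourier transform in $\tau$, with dual variable $\lambda$, and the Fourier series in $\varphi$. For the mode $n\ne0$, \eqref{geq} becomes
\[
(\Omega+\nu\lambda/n)\hat g_n=(in)^{-1}(\hat F_{1,n}+\hat F_{2,n}).
\]
Different angular modes are orthogonal in $L^2$, $H^1$ and $H^{-1}$. Lemma~\ref{resolvent}, Plancherel's theorem and $\int|\varsigma'|^2\le h^{-2}$ give
\[
\int\|\by^{-1}(1-\cP_0)g\|_{L^2}^2\dd\tau\lesssim h^2(\cN+\nu^{10}\ve_1^2).
\]
The set where $\varsigma<1$ has length at most $h^2$, and $[p]\le\sX$ there. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s6}

\begin{proof}[Proof of Theorem~\ref{main}]
In Steps 1--3 we consider the solution of Section~\ref{setup}, on an interval where \eqref{boot} holds.

\smallskip
\noindent\textbf{Step 1. Bootstrap estimate.}
Integrate \eqref{EI} from $\tau_0$, where $\cE=0$. Proposition~\ref{coercive}, Lemma~\ref{moments} and Proposition~\ref{mixing} give $\cN\lesssim\mu\cN+\nu^{10}\ve_1^2$. For small $\nu$ we absorb the first term. Since $t_1$ may be replaced by any earlier time,
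\begin{equation}\label{final}
\sX(t)^2+\int_{\tau_0}^{\log t}\sD^2\dd\tau\lesssim\nu^{10}\ve^2\qquad\text{on }[t_0,t_1].
\end{equation}
By Lemma~\ref{moments}, we also have
\begin{equation}\label{phaseerr}
|\vt-\vt_a|\le2\beta\int_{t_0}^t|\alpha_*|\dd t\lesssim\nu^5t\le\ve^2.
\end{equation}

\noindent\textbf{Step 2. The gradient of the swirl.}
By \eqref{uomega}, the vorticity also involves $\nabla V$. Subtracting $\RR_2^a$ from $\RR_2=0$ gives
\[
(\cT+1-\Delta_2)V_*=-2(W-W_a)-\nu^{-1}\bigl(\{\Psi_a+\phi-\alpha_*b,V_*\}+\{\phi-\alpha_*b,V_a\}\bigr)-\RR_2^a.
\]
Let $g=\by^{12}V_*$ and $Y=\int|\nabla g|_\ve^2$. The functions $(\cT+1)\by^{12}$, $|\nabla\by^{12}|_\ve$ and $\Delta_0\by^{12}$ are $O(\by^{12})$. By (a6), \eqref{B1} and Lemma~\ref{moments}, it follows that
\[
(\cT+1-\Delta_0)g=F,\qquad \|F\|_{L^2}\lesssim\nu^{-1}\sD(1+Y^{1/2})+\nu^5\ve.
\]
Since $Y=\beta^{-1}\int|\nabla_\xx g|^2\dd x$, we have $\p_\tau Y=-2\int\Delta_0g\,(\Delta_0g+F)\le\frac12\|F\|_{L^2}^2$. Gronwall's lemma and \eqref{final} yield
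\begin{equation}\label{gradV}
Y\lesssim\nu^8\ve^2.
\end{equation}

\noindent\textbf{Step 3. Comparison with the Gaussian tube.}
By a rotation we may assume $\vt=0$. Let $x'=(a,0)$. By \eqref{dsigma} below, $\dist((x,0),\cC_0)\approx\ve|y|$. Hence, for a helical field $f$,
\begin{equation}\label{normeq}
\|f\|_{t,\vt}\approx\ve^2\|\by^{12}f(\cdot,0)\|_{L^2(dy)}.
\end{equation}
On $x_3=0$ we have
\[
e^{\nu t\Delta}\delta_{\cC_0}=(4\pi\ve^2)^{-3/2}\int_\R e^{-\sd_\sigma^2/4\ve^2}\,\kk(R_\sigma x')\dd\sigma.
\]
With $\sigma=\ve\varsigma$, we have $\ve^{-2}\sd_\sigma^2\gtrsim|y|^2+\varsigma^2$ and
\[
\ve^{-2}\sd_\sigma^2=|y|^2+(\beta\varsigma-ay_2)^2+O\bigl(\ve(|y|+|\varsigma|)^3\bigr).
\]
Integration in $\varsigma$ gives
\begin{equation}\label{heat}
\beta\ve^2e^{\nu t\Delta}\delta_{\cC_\vt}=G\kk+O(\ve e^{-c|y|^2}).
\end{equation}
If $|\vt-\vt'|\le\ve$, the norms for the two phases are equivalent, and differentiating the heat kernel gives
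\begin{equation}\label{shift}
\|e^{\nu t\Delta}(\delta_{\cC_\vt}-\delta_{\cC_{\vt'}})\|_{t,\vt}\lesssim|\vt-\vt'|/\ve.
\end{equation}
On the other hand, \eqref{uomega} shows that
\begin{equation}\label{pointwise}
|\beta\ve^2\omega-G\kk|^2=b\,(W-G)^2+\ve^2b^{-1}|\nabla V|_\ve^2.
\end{equation}
Combining (a3) with \eqref{final}--\eqref{pointwise}, we obtain
\begin{equation}\label{physical}
\|\omega-e^{\nu t\Delta}\delta_{\cC_{\vt_a}}\|_{t,\vt_a}\lesssim\ve,\qquad
\|v+2\nu tw\|_{L^2(\DD)}\approx\ve\|V+2W\|_{L^2}\lesssim\ve^2.
\end{equation}

In particular, $\omega$ is bounded in $L^1\cap L^2$ on $[t_0,t_1]$, with a bound independent of $t_1$. Estimate \eqref{final} improves \eqref{boot}, and it gives $|\int x\zeta\dd x|=a+O(\ve)$. By continuity, the solution exists and satisfies \eqref{physical} on all of $[t_0,\nu^{-s}]$.

\smallskip
\noindent\textbf{Step 4. The singular initial data.}
Let $t_0\to0$ with $\nu$ fixed. By \eqref{physical} and parabolic smoothing, $\langle x\rangle^{12}\nabla^j\omega$ is bounded in $L^2$ on compact subintervals of $(0,\nu^{-s}]$, uniformly in $t_0$. A subsequence converges, locally smoothly and in $L^1\cap L^2$, to a helical solution. The limit satisfies \eqref{physical} by Fatou's lemma.

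Return to the original Galilean frame and put $\bar\vt=\vt_a-t/2\pi$. Then \eqref{physical} gives \eqref{mainest} and \eqref{mainswirl}, and (a5) gives \eqref{mainspeed}. As $t\to0$ we have $\bar\vt=O(t\ell)=o(\ve)$, so \eqref{trace} follows from \eqref{shift}. Uniqueness is proved in Section~\ref{unique}.
\end{proof}

\appendix
\section{Auxiliary proofs}\label{appA}

We prove the lemmas of Section~\ref{s2} and the uniqueness statement.

\subsection{Proof of Lemma~\ref{reduction}}

Here derivatives refer to $\xx$ and brackets to $x$. We have $\curl(\kk/b)=2\kk/b^2$. For a helical field $F$,
\begin{equation}\label{helid}
\nabla(\kk\cdot F)=\kk\times\curl F,\qquad \curl(\kk\times F)=\kk\dv F.
\end{equation}
For helical functions put $\langle f,g\rangle=(f\kk+\kk\times\nabla g)/b$. By \eqref{helid}, these are exactly the divergence-free helical fields, and
\[
\langle f,g\rangle\times\kk=\nabla g,\qquad \langle f,g\rangle\cdot\nabla f_1=\{g,f_1\},\qquad
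\curl\langle f,g\rangle=\langle bLg+2f/b,\,-f\rangle
\]
for helical $f_1$. Writing $u=\langle v,\psi\rangle$, we get $L\psi=\zeta$, $\omega=\langle bw,-v\rangle$ and $\curl\omega=\langle2w-bLv,-bw\rangle$. This gives \eqref{uomega} and $\omega_3=\zeta+\dv_x(xv/b)$.

Since $\nabla v=\kk\times\omega$ decays, $v$ has a limit at infinity. We compute it from the average of $ru_\theta+u_3$ over $\theta$ and $x_3$, using Stokes' theorem. If the circulation is $m$ and $u\to-me_3/2\pi$, the limit is zero. Then $\int\zeta=m$. The same formulas prove the last assertion of the lemma.

The field $F=\p_tu+\omega\times u+\nu\curl\omega$ is helical and curl-free. By \eqref{helid}, the function $\kk\cdot F=\p_tv+\{\psi,v\}+\nu(2w-bLv)$ is constant in space. It tends to zero at infinity, so it vanishes. It follows that $\dv(F\times\kk/b)=0$. Since $(\omega\times u)\times\kk=bwu-v\omega$, this is the first equation in \eqref{system}.

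It remains to compute $\psi$. The field $v\kk/b$ decays, is divergence-free, and has curl $\omega-\zeta\kk$. Hence $u=v\kk/b+\curl\mathbf A-me_3/2\pi$, where
\[
\mathbf A(\xx)=\frac1{4\pi}\lim_{S\to\infty}\Bigl(\int_{|x_3'|<S}\frac{(\zeta\kk)(\xx')}{|\xx-\xx'|}\dd\xx'-2me_3\log S\Bigr).
\]
The field $\mathbf A$ is helical. By \eqref{helid},
\begin{equation}\label{gradpsi}
\nabla\psi=\Bigl(\curl\mathbf A-\frac{m}{2\pi}e_3\Bigr)\times\kk=\nabla\Bigl(\frac{m|x|^2}{4\pi}-\kk\cdot\mathbf A\Bigr).
\end{equation}
Substituting $\xx'=(R_\sigma x',\sigma)$, we find $\psi=\int\cG\zeta$ up to a constant. This computation applies to every decaying $\zeta$, so $L\cG=\delta$.\qed

\subsection{Proof of Lemma~\ref{identities}}

Apart from $\p_\tau Z$, the expression $\RR_1$ is a divergence. This gives the first identity. For the second, we work in the variable $x$. We multiply the two equations \eqref{system}, with their residuals, by $b$ and $2/b$, and note that $bw=b\zeta+2v/b$. The viscous terms cancel because $Lb=4/b^2$. We have $\int b\{v,v/b\}=0$ and
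\[
\int b\{\psi,w\}+\frac2b\{\psi,v\}=2\int\zeta\,\p_\theta\psi=0,
\]
since $\cG$ is symmetric and invariant under rotations. Rescaling gives \eqref{impulse}. For \eqref{phase}, multiply $\nu\RR_1$ by $y_2$ and use
\[
M_2[\cT Z]=(\p_\tau+\tfrac12)M_2[Z],\qquad \int y_2\{F,f\}=-\int f\p_1F,\qquad \Delta_2y_2=-\ve^2(1+2/b)y_2.
\]
This proves the lemma.\qed

\subsection{Proof of Lemma~\ref{kernel}}

\noindent\textbf{Step 1. Global bounds.}
From $|x-x'|\le|x-R_\sigma x'|+|\sigma||x'|$ we get
\begin{equation}\label{dsigma}
\sd_\sigma\ge\max\bigl(|\sigma|,\ |x-x'|/\sqrt{b'}\bigr).
\end{equation}
For $\zeta=\delta_{x'}$, the Biot--Savart law gives $|\curl\mathbf A|\lesssim\sqrt{b'}\int\sd_\sigma^{-2}\dd\sigma\lesssim b'/|x-x'|$. With \eqref{gradpsi}, this proves \eqref{K1}. For $|\sigma|\ge1$ we have $|\sd_\sigma^{-1}-|\sigma|^{-1}|\lesssim bb'|\sigma|^{-3}$, and the derivatives of $\sd_\sigma^{-1}$ in $(x,x')$ are locally $O(|\sigma|^{-3})$. Hence the part of \eqref{green} away from $\sigma=0$ is smooth, and \eqref{dsigma} gives
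\begin{equation}\label{Gglobal}
|\cG(x,x')|\lesssim(bb')^2\bigl(1+\log_+|x-x'|^{-1}\bigr).
\end{equation}

\noindent\textbf{Step 2. The singularity.}
Let $x$ and $x'$ be close to $x_0=(a,0)$. Then $\sigma\mapsto\sd_\sigma^2$ has a nondegenerate minimum $d^2(x,x')$ near zero. The Morse lemma with parameters gives a smooth coordinate $\varsigma$ in which $\sd_\sigma^2=d^2+\varsigma^2$. Minimizing the quadratic part of $\sd_\sigma^2$, we find
\[
d^2=\mathsf g(x,x')(x-x')\cdot(x-x'),\qquad \mathsf g(x,x)={\rm Id}-b^{-1}x^\perp\otimes x^\perp,
\]
with a smooth matrix $\mathsf g$. Up to a smooth function,
\[
\cG=-\frac1{4\pi}\int_{-c}^c\frac{f(x,x',\varsigma)}{\sqrt{d^2+\varsigma^2}}\dd\varsigma,\qquad f\text{ smooth},\quad f(x,x,0)=\sqrt b.
\]
Expand $f$ in $\varsigma$ with a remainder of order $2J$. The odd powers do not contribute. The power $\varsigma^{2j}$ contributes a smooth multiple of $d^{2j}\log d^2$ plus a smooth function. The remainder contributes a $C^{J-1}$ function. Therefore
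\begin{equation}\label{PQ}
\cG=P\log d^2+Q,\qquad P(x,x)=\frac{\sqrt b}{4\pi},
\end{equation}
where $P$ is smooth and $Q$ has any prescribed finite regularity.

\smallskip
\noindent\textbf{Step 3. Expansion.}
Let $e=(z_1,\beta z_2)/|z|$. For $\ve(|y|+|y'|)\le c$, \eqref{PQ} reads
\begin{equation}\label{Klocal}
\beta K_\ve=P\,\bigl(\log|z|^2-2\ell+\log(\mathsf ge\cdot e)\bigr)+Q.
\end{equation}
At $x=x'=x_0$ we have $\mathsf ge\cdot e=1$. Let $\beta\ve^nK_n$ be the term of degree $n$ in the Taylor expansion of \eqref{Klocal} in $(x-x_0,x'-x_0)$, with $\ell$ and $z$ frozen. Then $K_n$ is a homogeneous polynomial of degree $n$ in $(y,y')$. Its coefficients are combinations of $\log|z|-\ell$ and of even polynomials in $z/|z|$. This gives the form of $K_0$ and $K_1$, the parity in $(y,y')$, and the mapping property. The other two symmetries are inherited from $K_\ve$.

In this region $|\log|z||\lesssim\ell+|z|^{-1}$, so Taylor's formula gives \eqref{K2}. It also gives
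\[
|\nabla_yE_0|\lesssim\ve(\ell+|z|^{-1})+\ve(|y|+|y'|)|z|^{-1},
\]
and \eqref{K3} follows from $|y|\le|z|+|y'|$. Outside this region $\ve\by\langle y'\rangle\gtrsim1$, and $\ve\langle y'\rangle\gtrsim1$ if $|y|\le2/h$. There we estimate $K_\ve$ and each $K_j$ separately, using \eqref{K1} and \eqref{Gglobal}.\qed

\subsection{Proof of Lemma~\ref{speed}}

By symmetry we may replace $\p_{y_1}$ by $\frac12(\p_{y_1}+\p_{y_1'})$, which does not act on $z$. By \eqref{Klocal}, the quantity to be computed is
\[
S_0=\frac1{2a}\frac{d}{dr}\Big|_{r=a}\Bigl[\frac{\sqrt b}{4\pi}\int\log\Bigl(\ve^2z_1^2+\frac{\ve^2\beta^2z_2^2}{b}\Bigr)\frac{e^{-|z|^2/8}}{8\pi}\dd z+Q(r)\Bigr],
\]
where $Q(r)$ is the value of $Q$ at $x=x'=(r,0)$. The mean of $\log|z|^2$ is $\log8-\gamma_E$, and the mean of $z_2^2/|z|^2$ is $\frac12$. Hence
\begin{equation}\label{S0}
S_0=\frac{\log(8\ve^2)-\gamma_E-1}{8\pi\beta}+\frac{Q'(a)}{2a}.
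\end{equation}
As $x'\to x$, the part $|\sigma|<\eta$ of the integral in \eqref{green} is $2\sqrt b\log(2\sqrt b\,\eta/d)+O(\eta)+o(1)$. On the diagonal $\sd_\sigma^2=2r^2(1-\cos\sigma)+\sigma^2$, and so
\[
Q(r)=\frac{r^2}{2\pi}-\frac1{2\pi}\lim_{\eta\to0,\ S\to\infty}\Bigl[\sqrt b\log(2\sqrt b\,\eta)+\int_\eta^S\frac{1+r^2\cos\sigma}{\sd_\sigma}\dd\sigma-\log S\Bigr].
\]
The $r$-derivative of the bracket converges locally uniformly. Thus
\[
\frac{Q'(a)}{2a}=\frac1{2\pi}-\lim_{\eta\to0}\Bigl[\frac{\log(2\beta\eta)+1}{4\pi\beta}
+\frac1{2\pi}\int_\eta^\infty\Bigl(\frac{\cos\sigma}{\sd_\sigma}-\frac{(1-\cos\sigma)(1+a^2\cos\sigma)}{\sd_\sigma^3}\Bigr)d\sigma\Bigr].
\]
An integration by parts gives
\[
\int_\eta^\infty\frac{\cos\sigma}{\sd_\sigma}\dd\sigma=-\frac1\beta+o(1)+\int_\eta^\infty\frac{a^2\sin^2\sigma+\sigma\sin\sigma}{\sd_\sigma^3}\dd\sigma.
\]
Let $I(\eta)$ be the expression \eqref{cutoff} with lower limit $\eta$. Substituting in \eqref{S0}, we obtain
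\[
S_0=\frac1{2\pi}+\lim_{\eta\to0}\Bigl[I(\eta)+\frac1{4\pi\beta}\log\frac{l(t)}{\beta\eta}\Bigr].
\]
Since $I(\eta)=\frac1{4\pi\beta}\log\eta+{\rm const}+O(\eta^2)$, the limit is $I(l(t)/\beta)+O(\ve^2)$.\qed

\subsection{Proof of uniqueness}\label{unique}

Here $\nu$ is fixed, and $o(1)$ refers to $t\to0$. We use a truncation of the Gaussian weight of \cite{GW}; a related truncation appears in \cite{Ga}.

Let $\omega^1,\omega^2$ be helical solutions that satisfy \eqref{trace}. Their circulations are constant, hence equal to one. We use \eqref{coords} with $\vt=t/2\pi$ for both, and put $U^i=\ve V^i$. By \eqref{normeq}, \eqref{heat} and \eqref{pointwise}, $\by^{12}(W^i-G)$ and $\by^{11}\nabla U^i$ tend to zero in $L^2$. Since $U^i$ vanishes at infinity, the inequalities of Hardy and Sobolev give
\begin{equation}\label{Uzero}
\|\by^{10}(Z^i-G)\|_{L^2}+\|\by^{10}U^i\|_{L^2}+\|U^i\|_{L^4}=o(1).
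\end{equation}

For a large number $n$, we now take $H=\min(e^{|y|^2/4},n\by^{20})$. The first function is the smaller one on a disc $\I$, whose radius $\rho_n$ tends to infinity with $n$. Define $\varrho$, $\cU$, $\cQ$ and the three norms from this weight as in Section~\ref{s4}. Once $\ve\rho_n\le1$, we have $H\gtrsim\by^{20}$ and $|\nabla\log H|_\ve\lesssim\varrho$, uniformly in $n$. These properties suffice for the proofs of \eqref{tilde} and \eqref{B1}. By \eqref{K1} and the Hardy--Littlewood--Sobolev inequality, $\uu[K_\ve f]$ is bounded in $L^4+L^\infty$ by $C\|f\|_X$. Hence
\begin{equation}\label{bilinear}
\|\{K_\ve f,g\}\|_{D'}\lesssim\min\bigl(\|f\|_X\|g\|_D,\ \|f\|_D\|g\|_X\bigr).
\end{equation}

Let $q=Z^1-Z^2$, $p=U^1-U^2$ and $\phi=K_\ve q$, and define $\sX$ and $\sD$ as before. Then $m[q]=0$ and $\sX=o(1)$. In terms of $U$,
\[
t\cB=\nu^{-1}\bigl(\ve\{\Phi,2U/b^2\}+\tfrac1{2\beta^2}\{U^2,1/b\}\bigr).
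\]
Subtract the equations \eqref{scaled} for the two solutions. By \eqref{elem}, \eqref{Uzero} and \eqref{bilinear}, the two expressions
\[
\cT q-\Delta_0q+\nu^{-1}\bigl(\{K_\ve G,q\}+\{\phi,G\}\bigr),\qquad
\cT p-\Delta_0p+\tfrac12p+\nu^{-1}\{K_\ve G,p\}
\]
are $o(1)\sD$ in $D'$. We test them with $Hq$ and $Hp$.

The function $\{K_\ve G,\log H\}$ tends to zero uniformly. On bounded sets this holds because $\nabla K_\ve G\to\nabla\Upsilon$ and $H$ is radial, and for large $|y|$ it follows from \eqref{K1}. In $\int Hq\{\phi,G\}$ we may replace $\phi$ by $\phi_0=\Delta^{-1}q$ at a cost $o(1)\sD^2$, by \eqref{K2}. With $e^{|y|^2/4}$ in place of $H$, the integral is a multiple of $\int q\,\p_\varphi\phi_0=0$. Therefore
\[
\Bigl|\int Hq\{\phi_0,G\}\Bigr|\lesssim\int_{|y|\ge\rho_n}|y||q||\nabla\phi_0|\lesssim n^{-1/2}\sD^2.
\]
We arrive at
\[
\tfrac12\p_\tau\bigl(\|q\|_X^2+\|p\|_X^2\bigr)+\cQ[q]+\cQ[p]+\tfrac12\|p\|_X^2\le\bigl(C\nu^{-1}n^{-1/2}+o(1)\bigr)\sD^2.
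\]

For large $n$ and small $t$, we have $\cU=|y|^2/16+o(1)$ on $\I$ and $\cU\ge4$ outside $\I$. By \eqref{Q}, $\cQ[p]+\frac12\|p\|_X^2\ge c\|p\|_D^2$. The harmonic oscillator $-\Delta+|y|^2/16-\frac12$ has the ground state $e^{-|y|^2/8}$, with eigenvalue zero, and a spectral gap. We use this in place of \eqref{P2} in the partition argument of Proposition~\ref{coercive}, with $\rho_n$ in place of $\sqrt\ell$. Since $m[q]=0$, we obtain $\cQ[q]\ge c\|q\|_D^2$. The constant $c$ does not depend on $n$.

Choose $n$ so large that $C\nu^{-1}n^{-1/2}$ is small compared with $c$. Then $\|q\|_X^2+\|p\|_X^2$ is nonincreasing for small $t$, and it tends to zero as $t\to0$. Hence $\omega^1=\omega^2$ for small $t$. The local theory recalled in Section~\ref{setup} extends the equality to the whole interval.\qed

\end{document}
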